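\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}

\begin{document}
\title[Point Spectrum for Substitution Hamiltonians]{Exceptional Energies and Point Spectrum for Primitive Substitution Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a one-dimensional Schr\"odinger operator with a primitive substitution potential can have eigenvalues, and even pure point spectrum. The argument is organized around exceptional energies, at which the transfer matrices of the building blocks share an eigenvector. One such energy is an eigenvalue of a Rudin-Shapiro operator. For a class of two-letter substitutions we prove that, at every coupling, the spectral measure of the origin is pure point and eigenvalues are dense in the spectrum. In some of these models exceptional energies produce power-law transport from the same initial state. In another they are all expelled from the spectrum at strong coupling, and the operator has a basis of stretched exponentially decaying eigenfunctions.
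\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega$ be the two-sided subshift of a primitive substitution, and let $V$ be an aperiodic potential obtained from an element of $\Omega$ by assigning a real number to each letter. Our subject is the operator
\begin{equation}\label{oper}
H\psi(n)=\psi(n+1)+\psi(n-1)+V(n)\psi(n)
\end{equation}
in $\ell^2(\Z)$. We write $\mu$ for the spectral measure of the pair $(H,\delta_0)$. The spreading of $\delta_0$ is described by the exponents
$$
\beta^-(p)=\liminf_{T\to\infty}\frac{1}{\log T}\log\left(\frac1T\int_0^\infty e^{-2t/T}\sum_n|n|^p|\langle\delta_n,e^{-itH}\delta_0\rangle|^2\,dt\right).
$$

Two spectral properties are shared by all these operators. The absolutely continuous spectrum is empty \cite{hks,k,ls}, and the spectrum has zero Lebesgue measure \cite{l}. Whether they can have eigenvalues is a long-standing question; see the surveys \cite{d3,deg}. The available theorems all point to a negative answer. There are no eigenvalues for any element of the Fibonacci subshift \cite{dkl,su} or the period doubling subshift \cite{d2}. There are none for a generic element if the subshift contains arbitrarily long palindromes \cite{hks}, and none for almost every element if it contains a fourth power \cite{d1}. The standard example that has escaped these methods is the Rudin-Shapiro sequence; compare \cite{al}. Normalizable states for it have been reported in the physics literature \cite{djr}, and an eigenvalue has been constructed for a non-primitive substitution \cite{eg}. To our knowledge, no eigenvalue of \eqref{oper} has been established in the primitive case.

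Our starting point is the idea behind the dynamical results of Damanik, S\"ut\H{o}, and Tcheremchantsev \cite{dst}, which continue \cite{dt}. One looks for isolated energies at which the algebra of the transfer matrices degenerates, and draws conclusions about $H$ from these energies alone. In \cite{dst} the degeneracy gives power-law bounds, and hence transport. This works whatever the spectral type, as is seen in random models with pure point spectrum \cite{jss,lwz,nx}. We use the same degeneracy to decide the question of eigenvalues.

We obtain three results. First, the Rudin-Shapiro operator with coupling $2^{1/4}$ has the eigenvalue zero, for an explicit element of the subshift. Second, for an infinite class of two-letter substitutions and every nonzero coupling, the operator associated with a fixed point has dense point spectrum, and $\mu$ is pure point. For part of this class we also have $\beta^-(p)\ge(p-5)/2$. Thus the coexistence of point spectrum and transport known from the random dimer model occurs in a substitution model. Third, the fixed point of
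\begin{equation}\label{example}
a\mapsto abaabbbb,\qquad b\mapsto bbaabbbb
\end{equation}
with the letter $a$ at the origin gives an operator with pure point spectrum at strong coupling. These statements concern particular elements of $\Omega$. We do not decide whether point spectrum can occur for almost every element of a primitive substitution subshift.

Section~\ref{two} collects the consequences of an exceptional energy. The Rudin-Shapiro model is treated in Section~\ref{three}. Section~\ref{four} introduces the two-letter class and contains the results for arbitrary coupling, and Section~\ref{five} proves complete localization for \eqref{example}.

\section{Eigenvalues and Transport Derived From Exceptional Energies}\label{two}

For a solution $\psi$ of the difference equation $H\psi=E\psi$, put $\Psi(n)=(\psi(n+1),\psi(n))^T$. The transfer matrices are defined by $\Psi(n)=M(n,m;E)\Psi(m)$, so that
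$$
M(n,n-1;E)=\begin{pmatrix}E-V(n)&-1\\1&0\end{pmatrix}.
$$
We shall use \cite[Theorem~1(c)]{dst}, translated by one site: if $V$ is bounded and $\|M(n,m;E)\|\le C(1+|n|+|m|)^\alpha$ for one energy $E$ and all $n,m$, then
\begin{equation}\label{dstbound}
\beta^-(p)\ge\frac{p-1-4\alpha}{1+\alpha}\quad\mbox{for every }p>0.
\end{equation}

Cut $\Z$ into blocks at the points $n_m=n_0+m\ell$, $m\in\Z$. We call $E\in\R$ \emph{exceptional} for this partition if there is a nonzero $\Phi\in\R^2$ with
$$
M(n_{m+1},n_m;E)\Phi=s_m\Phi\quad\mbox{for all }m\in\Z.
$$
The numbers $s_m$ are its \emph{multipliers}. Define $h:\Z\to\R$ by $h(0)=0$ and $h(m+1)-h(m)=\log|s_m|$.

\begin{prop}\label{exc}
Let $V$ be bounded and let $E$ be exceptional.\\[1mm]
{\rm (a)} There is a nonzero solution with $|\psi(n)|\le Ce^{h(m)}$ for $n_m\le n<n_{m+1}$. In particular, $E$ is an eigenvalue if $\sum_me^{2h(m)}<\infty$.\\[1mm]
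{\rm (b)} If $|s_m|=1$ for all $m$, then $\beta^-(p)\ge(p-5)/2$ for every $p>0$.\\[1mm]
{\rm (c)} If $s_m=s$ for all $m$, then $E$ is not an eigenvalue. If in addition $|s|\ne1$, then no nonzero solution is polynomially bounded.
\end{prop}

\begin{proof}
Transfer matrices over at most $\ell$ sites are uniformly bounded, so it suffices to look at the points $n_m$. For (a), take $\Psi(n_0)=\Phi$. In a basis beginning with $\Phi$, the block matrices are upper triangular, with diagonal $(s_m,s_m^{-1})$ and bounded corner entry. In case (b) their products grow at most linearly, and \eqref{dstbound} applies with $\alpha=1$. In case (c) the second coordinate of $\Psi(n_m)$ equals $cs^{-m}$, and if $c=0$ the first equals $c's^m$. A nonzero two-sided geometric sequence is never square-summable, and it is polynomially bounded only if $|s|=1$.
\end{proof}

\noindent\textit{Remark.} Part (b) is the mechanism of \cite[Theorem~3]{dst}. Part (a) asks for a Birkhoff sum that tends to $-\infty$ in both directions. Such sums are also behind the wandering intervals of Camelier and Gutierrez \cite{cg}.

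\section{The Rudin-Shapiro Model}\label{three}

The Rudin-Shapiro sequence is given by $r(0)=1$, $r(2n)=r(n)$, and $r(2n+1)=(-1)^nr(n)$ for $n\ge0$. We extend it to $\Z$ in two ways:
$$
r^\pm(n)=r(n),\qquad r^\pm(-1-n)=\pm(-1)^nr(n)\qquad(n\ge0).
$$
One checks directly that
\begin{equation}\label{rsrec}
r^\mp(2n)=r^\pm(n),\qquad r^\mp(2n+1)=(-1)^nr^\pm(n)\qquad(n\in\Z).
\end{equation}
Label a site $a$ or $d$ if it is even and $b$ or $c$ if it is odd, with $a,b$ standing for the value $+1$. Then \eqref{rsrec} is the primitive substitution $a\mapsto ab$, $b\mapsto ac$, $c\mapsto db$, $d\mapsto dc$. The sequences $r^+$ and $r^-$ are the fixed points of its square with seeds $b.a$ and $c.a$. Both seeds occur in the one-sided fixed point $abacab\ldots$, so both sequences belong to the subshift.

\begin{theorem}\label{rs}
Let $V=2^{1/4}r^-$. Then $0$ is an eigenvalue of $H$, and the eigenfunction satisfies $|\psi(n)|\le Ce^{-c\sqrt{|n|}}$ with $c>0$.
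\end{theorem}

\begin{proof}
By three applications of \eqref{rsrec}, the restriction of $r^-$ to $\{8m,\ldots,8m+7\}$ is $r^+(m)P$ for even $m$ and $r^+(m)Q$ for odd $m$, where
$$
P=(+,+,+,-,+,+,-,+),\qquad Q=(+,+,+,-,-,-,+,-).
$$
Put $\lambda=2^{1/4}$. Multiplying out, we find that the transfer matrices of $\lambda P$ and $\lambda Q$ at $E=0$ are
$$
M_P=\begin{pmatrix}-1-2\sqrt2&(2+2\sqrt2)\lambda\\2\lambda&-1-2\sqrt2\end{pmatrix},\qquad
M_Q=\begin{pmatrix}2\sqrt2-1&2\lambda\\(2\sqrt2-2)\lambda&2\sqrt2-1\end{pmatrix}.
$$
In both, the quotient of the off-diagonal entries is $\kappa^2=1+\sqrt2$. Hence
$$
M_P=-e^{-\xi Z},\qquad M_Q=e^{\eta Z},\qquad Z=\begin{pmatrix}0&\kappa\\ \kappa^{-1}&0\end{pmatrix},
$$
where $\kappa,\xi,\eta>0$, $\cosh\xi=2\sqrt2+1$, and $\cosh\eta=2\sqrt2-1$. Since $\cosh2\eta=17-8\sqrt2>\cosh\xi$, we have
\begin{equation}\label{xieta}
\eta<\xi<2\eta.
\end{equation}
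At $E=0$, changing the sign of the potential on a block of even length conjugates its transfer matrix by ${\rm diag}(1,-1)$. This replaces $Z$ by $-Z$. Therefore $0$ is exceptional for the partition $n_m=8m-1$. Choosing $\Phi$ with $Z\Phi=\Phi$, we get
$$
\log|s_m|=-\tfrac12\left[(\xi-\eta)+(-1)^m(\xi+\eta)\right]r^+(m).
$$

Let $A(n)=\sum_{j=0}^nr(j)$ and $B(n)=\sum_{j=0}^n(-1)^jr(j)$. Summation gives, for $n\ge0$,
\begin{align*}
2h(n+1)&=-(\xi-\eta)A(n)-(\xi+\eta)B(n),\\
2h(-n-1)&=-(\xi+\eta)A(n)+(\xi-\eta)B(n).
\end{align*}
Brillhart and Morton \cite{bm} proved that $A(n)\ge\sqrt{3n/5}$ and $0\le B(n)\le\sqrt{3n}$ for $n\ge1$. By \eqref{xieta}, $\xi+\eta>3(\xi-\eta)>\sqrt5\,(\xi-\eta)>0$. Both expressions are therefore at most $-c\sqrt n$, and Proposition~\ref{exc}(a) completes the proof.
\end{proof}

\noindent\textit{Remark.} The special role of zero energy in this model, and the appearance of normalizable states at particular couplings, are due to Dulea, Johansson, and Riklund \cite{djr}. We claim no priority for the exceptional pair $(E,\lambda)$. The point of Theorem~\ref{rs} is the square-summability on the whole line for an element of the subshift.

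\section{A Class of One-Hole Substitutions}\label{four}

Let $w=w_1\ldots w_N$ be a word over $\{+1,-1\}$, put $q=N+1$, and consider the substitution
$$
S(+1)=(+1)w,\qquad S(-1)=(-1)w.
$$
We make two assumptions:
\begin{itemize}
\item[(W1)] $w_1=w_{N-1}=w_N=-1$.
\item[(W2)] The letter $+1$ occurs in $w$, and each maximal run of it has even length.
\end{itemize}
Then $S$ is primitive. Define $u:\Z\to\{+1,-1\}$ by
$$
u(0)=+1,\qquad u(qm)=u(m),\qquad u(qm+j)=w_j\quad(1\le j\le N).
$$
This is a fixed point of $S$. It lies in the subshift because $u(-1)u(0)$ occurs in $w$. From the definition,
\begin{equation}\label{toeplitz}
u(mq^k+n)=u(n)\quad\mbox{for }m\in\Z,\ 0<|n|<q^k.
\end{equation}
If $u(m)=-1$, the translates $u(mq^k+\cdot)$ therefore converge to the sequence $u^-$ that differs from $u$ only at the origin. In particular, the subshift is aperiodic.

Let $P$ be the number of letters $+1$ in $w$, and set
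$$
d=q-P\ge4,\qquad\gamma=\frac{\log d}{\log q}.
$$

\begin{theorem}\label{main}
Assume {\rm (W1)} and {\rm (W2)}, and let $V=\lambda u$ with $\lambda\ne0$.\\[1mm]
{\rm (a)} The measure $\mu$ is pure point, and its atoms are dense in $\sigma(H)$. The eigenfunction belonging to an atom $E$ satisfies
\begin{equation}\label{decay}
|\psi(n)|\le C_E\exp(-c_E|n|^\gamma),\qquad c_E>0.
\end{equation}
{\rm (b)} If $w$ is a palindrome, for example $w=(-,-,+,+,-,-)$, then moreover
$$
\beta^-(p)\ge\frac{p-5}{2}\quad\mbox{for every }p>0.
$$
\end{theorem}

The proof uses decimation, a familiar tool for hierarchical potentials; compare \cite{kls}. Below, constants without a subscript depend only on $w$.

Suppose that, for every solution $\psi$ of $H\psi=E\psi$, the values $\psi_m=\psi(mq^k)$ satisfy
\begin{equation}\label{level}
\tau_k(\psi_{m+1}+\psi_{m-1})=(e_k-u(m))\psi_m,\qquad m\in\Z,
\end{equation}
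with $\tau_k\ne0$. This holds for $k=0$, with $\tau_0=1/\lambda$ and $e_0=E/\lambda$. Let $J(\tau)$ be the $N\times N$ Jacobi matrix with diagonal $w$ and off-diagonal entries $\tau$, and put $\chi_k=\det(e_k-J(\tau_k))$. If $\chi_k\ne0$ and $G=(e_k-J(\tau_k))^{-1}$, then \eqref{level} gives
\begin{equation}\label{cell}
(\psi_{qm+j})_{j=1}^N=\tau_k\left(\psi_{qm}\,G\delta_1+\psi_{qm+q}\,G\delta_N\right).
\end{equation}
Inserting this into the equations at the sites $qm$ and using $u(qm)=u(m)$, we obtain \eqref{level} at level $k+1$, with
\begin{equation}\label{map}
\tau_{k+1}=\tau_k^2G_{1N}=\frac{\tau_k^q}{\chi_k},\qquad e_{k+1}=e_k-\tau_k^2(G_{11}+G_{NN}).
\end{equation}
By \eqref{cell}, restriction to $q\Z$ is injective on solutions. It is thus a bijection between the two-dimensional solution spaces at levels $k$ and $k+1$.

We call $E$ \emph{regular} if $\chi_k\ne0$ for all $k$. The energies at which the procedure stops are exceptional:

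\begin{lemma}\label{stop}
Let $k$ be the first index with $\chi_k=0$, and let $v\ne0$ satisfy $J(\tau_k)v=e_kv$. Then $E$ is exceptional for the partition $n_m=mq^{k+1}$, and all its multipliers equal $-v_N/v_1$. The set of non-regular energies is countable and contains no eigenvalue of $H$.
\end{lemma}

\begin{proof}
Put $\ell=q^{k+1}$. The vector $(0,v_1,\ldots,v_N,0)$ extends to a solution of \eqref{level}. This comes from a solution $\phi$ of $H\phi=E\phi$ with $\phi(0)=\phi(\ell)=0$. Hence $E$ is an eigenvalue of the restriction of $H$ to $\{1,\ldots,\ell-1\}$, which proves countability.

By \eqref{toeplitz}, the blocks of length $\ell$ differ only at their last site, where $\phi$ vanishes. All block matrices therefore map $(1,0)^T$ to $s(1,0)^T$ with the same $s$, and $\phi(n+\ell)=s\phi(n)$. Equation \eqref{level} at $m=q$ reads $\phi_{q+1}=-\phi_{q-1}$, that is, $sv_1=-v_N$. The last assertion follows from Proposition~\ref{exc}(c).
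\end{proof}

At a regular energy, a small hopping term reproduces itself. For a solution with $\psi(0)=1$, put
$$
L_k=\max_{|m|\le2}|\psi(mq^k)|\ge1.
$$

\begin{lemma}\label{step}
There are $C_0\ge1$ and $\varepsilon_0\in(0,1/(2C_0)]$ with the following property. If $E$ is regular, $\psi(0)=1$, and $|\tau_k|L_k\le\varepsilon_0$, then $|\tau_{k+1}|\le C_0|\tau_k|^d$ and
\begin{equation}\label{screen}
|\psi_{qm+j}|\le C_0|\tau_k|\max(|\psi_{qm}|,|\psi_{qm+q}|)\qquad(m\in\Z,\ 1\le j\le N),
\end{equation}
where $\psi_m=\psi(mq^k)$.
\end{lemma}

\begin{proof}
We drop the index $k$. At $m=0$, equation \eqref{level} reads
\begin{equation}\label{origin}
e-1=\tau(\psi_1+\psi_{-1}).
\end{equation}
Thus $|e-1|\le2\varepsilon_0\le1$. Since $u(\pm1)=-1$, the equations at $m=\pm1$ give $|\psi_{\pm1}|\le2|\tau|L/(e+1)\le2\varepsilon_0$. Returning to \eqref{origin}, we get
$$
|e-1|\le4\varepsilon_0|\tau|.
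$$

By first-order perturbation theory \cite{ka}, $P$ eigenvalues of $J(\tau)$ have the form $1+\nu\tau+O(\tau^2)$, and the others are $-1+O(\tau)$. Here $\nu$ runs over the eigenvalues of the adjacency matrix of the set $\{j:w_j=+1\}$. By (W2) this set is a union of paths with an even number of vertices, so $\nu\ne0$. For small $\varepsilon_0$ it follows that
$$
\|G\|\le C/|\tau|,\qquad|\chi|\ge|\tau|^P/C.
$$
The second bound and \eqref{map} give the estimate for $\tau_{k+1}$. Next, $(e-J(\tau))\delta_1=(e+1)\delta_1-\tau\delta_2$, so $(e+1)G\delta_1=\delta_1+\tau G\delta_2$ and $\|G\delta_1\|\le C$. In the same way $\|G\delta_N\|\le C$. Now \eqref{screen} follows from \eqref{cell}.
\end{proof}

\begin{lemma}\label{loc}
Let $E$ be regular and $\psi(0)=1$. Suppose that $L_k$ grows at most exponentially in $k$, and that $|\tau_k|L_k\le\varepsilon_0$ for all $k\ge k_0$. Then $\psi$ satisfies \eqref{decay}.
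\end{lemma}

\begin{proof}
For $k\ge k_0$ we have $C_0|\tau_k|\le1/2$ and $C_0|\tau_{k+1}|\le(C_0|\tau_k|)^d$. Hence $C_0|\tau_k|\le2^{-d^{k-k_0}}$. Let $I_k=\{n:q^k\le|n|\le q^{k+1}\}$. Applying \eqref{screen} at levels $k$ and $k+1$, we obtain
$$
|\psi(n)|\le2^{-d^{k-k_0}}\max(L_{k+1},L_{k+2})\quad\mbox{for }n\in I_k\cap q^k\Z.
$$
By \eqref{screen} at levels $k-1,\ldots,k_0$, the same bound holds on $I_k\cap q^{k_0}\Z$. By \eqref{cell} at the remaining levels, it holds on all of $I_k$ up to a factor that depends only on $E$, $\lambda$, $w$, and $k_0$. Since $d^k$ is comparable to $|n|^\gamma$ on $I_k$, the lemma follows.
\end{proof}

It remains to show that $\tau_k$ becomes small, however weak the coupling is. Let $\Pi$ be the projection onto the cyclic subspace of $\delta_0$. Identify this subspace with $L^2(\mu)$ by the spectral theorem, and let $E\mapsto\psi_E(n)$ be the function corresponding to $\Pi\delta_n$. For $\mu$-almost every $E$, the sequence $\psi_E$ solves $H\psi_E=E\psi_E$ with $\psi_E(0)=1$. Since $\Pi$ commutes with $H$,
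\begin{equation}\label{bessel}
\int f(E)|\psi_E(n)|^2\,d\mu(E)\le\langle\delta_n,f(H)\delta_n\rangle
\end{equation}
for every bounded Borel function $f\ge0$. By Lemma~\ref{stop}, $\mu$-almost every energy is regular.

\begin{lemma}\label{wall}
As $k\to\infty$, the functions $E\mapsto\tau_k$ tend to zero in $\mu$-measure.
\end{lemma}

\begin{proof}
Let $\mu^-$ be the spectral measure of $\delta_0$ for the potential $\lambda u^-$. The two operators differ by a nonzero multiple of $\langle\delta_0,\cdot\rangle\delta_0$. By the Aronszajn-Donoghue theorem \cite[Chapter~12]{si}, the singular parts of $\mu$ and $\mu^-$ are mutually singular. Neither measure has an absolutely continuous part \cite{hks,k,ls}, so $\mu\perp\mu^-$. Given $\varepsilon>0$, we can therefore choose a continuous function $0\le f\le1$ with $\int(1-f)\,d\mu<\varepsilon$ and $\int f\,d\mu^-<\varepsilon$.

Let $u(m)=-1$. The translates of $H$ by $mq^k$ converge strongly to the operator with potential $\lambda u^-$. Hence \eqref{bessel} gives
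$$
\limsup_{k\to\infty}\int\min(1,|\psi_E(mq^k)|^2)\,d\mu(E)\le\int(1-f)\,d\mu+\int f\,d\mu^-<2\varepsilon.
$$
By (W1) this applies to $m=1,-1,-2$. Thus
$$
\zeta_k=\max_{m\in\{1,-1,-2\}}|\psi_E(mq^k)|
$$
tends to zero in $\mu$-measure.

Suppose that $\zeta_k\le1/4$. By \eqref{origin}, $|e_k-1|\le2\zeta_k|\tau_k|$. Equation \eqref{level} at $m=-1$ then yields
$$
(1-\zeta_k)|\tau_k|\le\zeta_k|e_k+1|\le2\zeta_k+2\zeta_k^2|\tau_k|.
$$
Consequently $|\tau_k|\le4\zeta_k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
(a) Form $L_k$ from $\psi_E$, and put $K_n^2=\sum_{l\ge0}4^{-l}L_{n+l}^2$. By \eqref{bessel}, $\int L_k^2\,d\mu\le5$, so $\int K_n^2\,d\mu\le7$ for every $n$. Together with Lemma~\ref{wall}, this shows that $|\tau_n|K_n\to0$ in $\mu$-measure. For $\mu$-almost every $E$ there is therefore an $n$ with $|\tau_n|K_n\le\varepsilon_0$.

Fix such $E$ and $n$, and note that $L_{n+l}\le2^lK_n$. We claim that
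$$
|\tau_{n+l}|\,2^lK_n\le\varepsilon_0\quad\mbox{for all }l\ge0.
$$
Indeed, if this holds for some $l$, then Lemma~\ref{step} applies and gives $|\tau_{n+l+1}|\le C_0\varepsilon_0|\tau_{n+l}|\le|\tau_{n+l}|/2$. So it holds for $l+1$. By Lemma~\ref{loc}, $\psi_E$ satisfies \eqref{decay}. Thus $\mu$ is carried by the countable set of eigenvalues of $H$, and \eqref{decay} holds at each atom.

For the density, let $I$ be an open interval with $\mu(I)=0$. The Borel transform $F$ of $\mu$ is analytic and real on $I$, and
$$
-1/F(z)=z-\lambda+m_+(z)+m_-(z).
$$
Here $m_\pm$ are the Borel transforms of the spectral measures of $\delta_{\pm1}$ for the restrictions of $H$ to the half-lines $\pm n\ge1$. The sum $m_++m_-$ is thus meromorphic and real on $I$, so both half-line operators have discrete spectrum there. Hence $I$ does not meet $\sigma_{\rm ess}(H)$. By minimality of the subshift, $\sigma_{\rm ess}(H)=\sigma(H)$. This proves that the support of $\mu$ is $\sigma(H)$.

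(b) Let $e_0$ be any eigenvalue of $J(1/\lambda)$, and put $E=\lambda e_0$. Since $w$ is a palindrome and the eigenvalue is simple, the eigenvector satisfies $v_N=\pm v_1$. By Lemma~\ref{stop}, $E$ is exceptional with multipliers of modulus one. Now apply Proposition~\ref{exc}(b).
\end{proof}

\noindent\textit{Remark.} In case (b) the potential is even, and the cyclic subspace of $\delta_0$ consists of all even sequences. On this subspace $H$ has a basis of eigenfunctions obeying \eqref{decay}. The transport bound comes from an energy that is not an eigenvalue.

\section{Complete Localization at Strong Coupling}\label{five}

Theorem~\ref{main} says nothing about the orthogonal complement of the cyclic subspace. We now show that this complement is trivial in a case where all multipliers stay far from the unit circle. Take
$$
w=(-,+,+,-,-,-,-),\qquad N=7,\quad q=8,\quad d=6.
$$
This is the substitution \eqref{example}, with $a=+1$ and $b=-1$.

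\begin{theorem}\label{strong}
There is $\lambda_0>0$ such that, for $|\lambda|\ge\lambda_0$, the operator with potential $V=\lambda u$ has pure point spectrum. Every eigenfunction satisfies \eqref{decay} with $\gamma=\log6/\log8$.
\end{theorem}

\begin{lemma}\label{invariant}
There are $C_1,\varepsilon_1>0$ with the following property. If $0<|\tau_k|\le\varepsilon_1$ and \eqref{level} has a nonzero polynomially bounded solution, then $\chi_k\ne0$ and $|\tau_{k+1}|\le C_1\tau_k^2$.
\end{lemma}

\begin{proof}
Write $\tau,e$ for $\tau_k,e_k$ and $\tau',e'$ for $\tau_{k+1},e_{k+1}$. The maximal runs of $w$ occupy the sites $\{2,3\}$, $\{1\}$, and $\{4,5,6,7\}$. By first-order perturbation theory, the eigenvalues of $J(\tau)$ are, up to $O(\tau^2)$,
$$
1\pm\tau,\qquad-1,\qquad-1+2\tau\cos(\pi l/5)\quad(1\le l\le4).
$$
They are separated by at least $c|\tau|$. As $\tau\to0$, the normalized eigenvectors converge to eigenvectors of the three corresponding paths.

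Let $v$ be a normalized eigenvector with eigenvalue $\theta$. Taking the residue of $G_{17}=\tau^6/\det(e-J(\tau))$ at $e=\theta$ gives
$$
|v_1v_7|=\tau^6\prod_{\theta'\ne\theta}|\theta-\theta'|^{-1}.
$$
If $\theta$ is near $-1$, then $|v_1v_7|\le C\tau^2$, and $v_1^2+v_7^2\ge c$. If $\theta$ is near $1$, then $|v_1v_7|\le C|\tau|^5$, and $(\theta+1)v_1=\tau v_2$ shows that $v_1^2\ge c\tau^2$. In both cases
\begin{equation}\label{lopsided}
|v_1v_7|\le C\tau^2(v_1^2+v_7^2).
\end{equation}
In particular $|v_1|\ne|v_7|$ for small $\tau$. The given solution of \eqref{level} comes from a solution of $H\psi=E\psi$, which is polynomially bounded by \eqref{cell}. Lemma~\ref{stop} and Proposition~\ref{exc}(c) therefore exclude $\chi_k=0$.

The equations at levels $k$ and $k+1$ now both have a nonzero polynomially bounded solution. This forces
\begin{equation}\label{range}
|e|\le1+2|\tau|,\qquad|e'|\le1+2|\tau'|.
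\end{equation}
Indeed, otherwise $|\psi_m|\le\vartheta\max(|\psi_{m-1}|,|\psi_{m+1}|)$ for all $m$ with some $\vartheta<1$, and iteration gives $\psi=0$.

Let $\theta$ be an eigenvalue of $J(\tau)$ closest to $e$, let $v$ be its normalized eigenvector, and put
$$
\rho=\frac{\tau^2(v_1^2+v_7^2)}{|e-\theta|}.
$$
The other eigenvalues are at distance at least $c|\tau|/2$ from $e$. We insert the spectral decomposition of $G$ into \eqref{map} and use \eqref{lopsided}. This gives
$$
|e'-e|\ge\rho-C|\tau|,\qquad|\tau'|\le C\tau^2\rho+C|\tau|^3.
$$
With \eqref{range} we obtain $\rho\le2+C|\tau|+C\tau^2\rho$. So $\rho\le3$ for small $\tau$, and $|\tau'|\le C_1\tau^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{strong}]
Choose $\lambda_0$ with $1/\lambda_0\le\min(\varepsilon_1,1/(2C_1))$. Let $\psi$ be a nonzero polynomially bounded solution of $H\psi=E\psi$. By Lemma~\ref{invariant} and induction, $E$ is regular and
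\begin{equation}\label{super}
C_1|\tau_k|\le2^{-2^k}\quad\mbox{for all }k\ge0.
\end{equation}

Suppose that $\psi(0)=0$, so that $\psi(1)\ne0$. Then \eqref{cell} and \eqref{map} give $\tau_k\psi(q^k)=\tau_{k+1}\psi(q^{k+1})$ for all $k$. Hence $\psi(q^k)=\tau_0\psi(1)/\tau_k$, which by \eqref{super} contradicts the polynomial bound.

We may thus assume that $\psi(0)=1$. Then $L_k$ grows at most exponentially in $k$, and $|\tau_k|L_k\to0$ by \eqref{super}. By Lemma~\ref{loc}, $\psi$ satisfies \eqref{decay}.

By Schnol's theorem (see \cite{df}), every spectral measure of $H$ is carried by the set of energies with a nonzero polynomially bounded solution. We have shown that all these energies are eigenvalues, and the theorem follows.
\end{proof}

\noindent\textit{Remark.} By (W1), every subshift of Section~\ref{four} contains the fourth power $(-1)^4$. Almost every one of its elements therefore has purely singular continuous spectrum \cite{d1}. In the situation of Theorem~\ref{strong}, both spectral types occur in pure form within a single minimal family, on the same Cantor set of measure zero.

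\end{document}
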